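\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BZ}{\mathbb Z}\nc{\BD}{\mathbb D}
\nc{\BL}{\mathbb L}\nc{\BA}{\mathbb A}\nc{\Gm}{\mathbb G_m}
\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\CC}{\mathcal C}
\nc{\CD}{\mathcal D}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}
\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}\nc{\CR}{\mathcal R}\nc{\CS}{\mathcal S}
\nc{\CT}{\mathcal T}\nc{\CU}{\mathcal U}\nc{\CV}{\mathcal V}
\nc{\CW}{\mathcal W}\nc{\CY}{\mathcal Y}\nc{\CZ}{\mathcal Z}
\nc{\fc}{\mathfrak c}\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}
\nc{\fl}{\mathfrak l}\nc{\fm}{\mathfrak m}\nc{\fp}{\mathfrak p}
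\nc{\fr}{\mathfrak r}\nc{\fs}{\mathfrak s}\nc{\ft}{\mathfrak t}
\nc{\fsl}{\mathfrak{sl}}
\nc{\chG}{{\check G}}\nc{\chH}{{\check H}}\nc{\chT}{{\check T}}
\nc{\chA}{{\check A}}\nc{\cha}{\check{\mathfrak a}}
\nc{\chal}{\check\alpha}
\nc{\Bun}{\on{Bun}}\nc{\LS}{\on{LS}}\nc{\LSi}{\on{LS}^{\on{irr}}}
\nc{\Gr}{\on{Gr}}\nc{\IC}{\on{IC}}\nc{\Per}{\on{Per}}
\nc{\Rep}{\on{Rep}}\nc{\RHom}{\on{RHom}}\nc{\Higgs}{\on{Higgs}}
\nc{\QCoh}{\on{QCoh}}\nc{\gr}{\on{gr}}\nc{\Sym}{\on{Sym}}
\nc{\CT@}{}
\nc{\ConT}{\on{CT}}\nc{\Ael}{\CA^{\on{ell}}}

\begin{document}

\title[Spherical periods]
{Periods of Hecke eigensheaves\\ along spherical subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a connected reductive spherical subgroup of a complex semisimple group $G$ of adjoint type. Using quasimaps into $G/H$, Gaitsgory and Nadler attached to $H$ a subgroup $\check H$ of the dual group $\check G$. We prove that the Hecke eigensheaf of an irreducible local system on a complex curve has a nonzero period along $H$ if and only if the local system reduces to $\check H$.

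The main point is the nonvanishing. We deduce it from the geometry of the Hitchin map, by means of the Feigin--Frenkel center and the new intersection theorem. The same method computes the Euler characteristic of the pairing of a Hecke eigensheaf with any holonomic D-module: up to sign, it is the degree of the characteristic cycle over the Hitchin base.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complex semisimple group $G$ of adjoint type, a connected reductive spherical subgroup $H\subset G$, and a smooth connected projective complex curve $C$ of genus $g\geq 2$. Here spherical means that a Borel subgroup has a dense orbit on the affine variety $X=G/H$. Symmetric subgroups are the basic examples.

In \cite{GN1,GN2}, Gaitsgory and Nadler studied Hecke operators on quasimaps from $C$ into $X$, and extracted from them a connected reductive subgroup $\chH$ of the dual group $\chG$. A principle going back to Jacquet, and formulated in general by Sakellaridis--Venkatesh \cite{SV}, predicts that such a subgroup should govern which automorphic forms have a nonzero integral over $H$. In this paper we prove the geometric form of this principle, in both directions, for the Hecke eigensheaves of irreducible local systems.

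We begin by recalling what was known. We then state our results, fix notation, and list the facts from the geometric Langlands correspondence on which we rely.

\subsection{Background}
To an irreducible $\chG$-local system $\sigma$ on $C$ there corresponds a perverse Hecke eigensheaf $\CF_\sigma$ on $\Bun_G$. Let $\fp:\Bun_H\to\Bun_G$ be the induction map. The \emph{period} of $\sigma$ along $H$ is the complex
$$
\Per_H(\sigma)=R\Gamma(\Bun_H,\fp^!\CF_\sigma).
$$
For the maximal torus of $\on{PGL}_2$, it is the exterior algebra of $H^1(C,\sigma)$, which plays the role of the central $L$-value in Hecke's integral (see \cite{FW}). The $L$-value may vanish, but the exterior algebra does not. So in geometry one may hope that reduction to $\chH$ is the only condition for a period to be nonzero.

This has been verified for particular subgroups by calculating the period, for instance by Lysenko \cite{Ly1,Ly2} and Feng--Wang \cite{FW}. The closest antecedent of our work is the recent treatment of the Gross--Prasad period by K.~Chen and Z.~Wang \cite{CW}, who also compute with differential operators at the critical level. A conjectural formula for a large class of periods is given by Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV}. It leaves out varieties with roots of type N, such as the one underlying Jacquet's orthogonal periods. For symmetric subgroups, the analogue of our theorem for Higgs bundles was conjectured by Baraglia--Schaposnik \cite{BS}.

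\subsection{Main result}
Say that $\sigma$ \emph{reduces to} $\chH$ if it is induced from an $\chH$-local system.

\begin{thm}\label{main}
Let $H\subset G$ be any connected reductive spherical subgroup, and let $\sigma$ be an irreducible $\chG$-local system. Then $\Per_H(\sigma)\neq 0$ if and only if $\sigma$ reduces to $\chH$.
\end{thm}

For symmetric subgroups, $\chH$ is the dual group of the corresponding real form \cite{CN}. Thus every irreducible $\sigma$ has a nonzero period when the real form is split, as for $\on{PSO}_n\subset\on{PGL}_n$. For the subgroup of type $A_5\times A_1$ in $E_6$, the period is nonzero exactly when $\sigma$ reduces to $F_4$. In general, Section~\ref{sroots} gives explicit generators of $\chH$ whenever some irreducible local system reduces to it.

We do not identify the period itself with a categorified $L$-value. We do compute its Euler characteristic, as a case of a formula which involves no subgroup. Put $N=\dim\Bun_G=(g-1)\dim G$. For a holonomic D-module $\CM$ on $\Bun_G$, let $\deg\CM$ be the number of points, counted with multiplicity, in which its characteristic cycle meets a general fiber of the Hitchin map.

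\begin{thm}\label{index}
For every holonomic D-module $\CM$ on $\Bun_G$ and every irreducible $\sigma$, we have
$$
\chi(\RHom(\CM,\CF_\sigma))=(-1)^N\deg\CM.
$$
In particular, $|\chi(\Per_H(\sigma))|$ is the number of pairs consisting of an $H$-bundle and an $\fh^\perp$-valued Higgs field over a general point of the Hitchin base of $G$, counted with multiplicity.
\end{thm}

This is an analogue for $\Bun_G$ of the formula of Franecki--Kapranov \cite{FK} on abelian varieties.

Here is the idea of the proof of Theorem~\ref{main}. The periods are dual to the fibers of a complex $\widehat\CP$ on the stack of irreducible local systems. The theory of Gaitsgory--Nadler confines the support of $\widehat\CP$ to the $\chH$-local systems. When nonempty, this locus is irreducible of codimension $2c$, where $c=(g-1)\dim\chG/\chH$. On the other hand, the Higgs bundles conormal to $\Bun_H$ sweep out a subvariety of codimension $c$ in the Hitchin base. By quantizing a vector bundle on a Hitchin fiber over this subvariety, we produce a cuspidal sheaf whose period is nonzero and lies in $2c+1$ consecutive degrees. It follows that at some point, $\widehat\CP$ is a nonzero complex of free modules of length at most $2c$. The support of such a complex has codimension at most $2c$, so it contains all the irreducible local systems which reduce to $\chH$.

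\subsection{Notation}
Choose a maximal torus and a Borel subgroup $T\subset B\subset G$. Let $U^-$ be the unipotent radical of the opposite Borel subgroup, $W$ the Weyl group, and $\Lambda$ the coweight lattice. We write $\alpha_i$ for the simple roots, $\chal_i$ for the simple coroots, and $\rho$ for half the sum of the positive roots. The Lie algebra of the dual torus $\chT$ is $\ft^*$. The $\alpha_i$ are the simple coroots of $\chG$, and they form a basis of the cocharacter lattice of $\chT$.

Put $\CO=\BC[[t]]$ and $\CK=\BC((t))$. For $\lambda\in\Lambda$, not necessarily dominant, let $\Gr_G^\lambda$ be the $G(\CO)$-orbit of $t^\lambda$ in the affine Grassmannian, and $V^\lambda$ the irreducible representation of $\chG$ with extremal weight $\lambda$.

We write $\Omega$ for the canonical bundle of $C$, and fix a square root of it. This gives a square root $\omega^{1/2}$ of the canonical bundle of $\Bun_G$. Constructible complexes are regarded as regular holonomic complexes of left D-modules, and $\BD$ denotes Verdier duality.

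\subsection{Bundles and Hecke eigensheaves}
Let $\tau$ be a rational coweight with $\langle\alpha_i,\tau\rangle\geq 2g-2$ for all $i$. Bundles of Harder--Narasimhan type $\leq\tau$ form a quasi-compact open substack $\Bun_G^{\leq\tau}$, which we call a \emph{truncation}. Restriction of D-modules to a truncation has a left adjoint \cite{DG2}.

On a truncation, the D-modules induced from coherent sheaves are compact generators, and $\BD$ preserves compact objects \cite{DG1}. Since quasi-coherent cohomology has finite amplitude there, $\RHom$ from a compact object to a bounded complex is bounded.

For $V\in\Rep(\chG^I)$, we write $H_V$ for the Hecke functor with legs indexed by the finite set $I$, and $H_{V,y}$ when there is one leg fixed at $y\in C$.

For a simply connected semisimple group $K$, the stack $\LS_K$ of de Rham local systems is irreducible of dimension $(2g-2)\dim K$ \cite[Section 2.11]{BD}. Let $\LSi\subset\LS_\chG$ be the open substack of irreducible local systems, those with no reduction to a proper parabolic subgroup. It is a smooth Deligne--Mumford stack of dimension $2N$.

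\begin{thm}\label{glc}
\cite{GLC,DG3,FR,AGKRRV}

(1) There is an equivalence $\BL$ from the category of cuspidal D-modules on $\Bun_G$ to $\QCoh(\LSi)$. It takes $H_{V,y}$ to tensor product with the tautological bundle $V_y$.

(2) There is a truncation $\CU$ such that every cuspidal object is the $*$-extension of its restriction to $\CU$.

(3) After a fixed shift of $\BL$, the object $\CF_\sigma=\BL^{-1}(\sigma_*\BC)$ is a perverse sheaf for all $\sigma\in\LSi$. It is compact as a D-module on $\Bun_G$. It is a Hecke eigensheaf with eigenvalue $\sigma$, and every such eigensheaf is its tensor product with a complex of vector spaces.

(4) If a cuspidal object $\CC$ has nilpotent singular support and $\BL(\CC)$ is perfect, then $\BL(\CC)$ has finite support.
\end{thm}

We fix $\CU$ as in (2) for the rest of the paper.

\section{The dual group}

The goal of this section is Proposition~\ref{structure}, which compares $\chH$ with the invariant theory of $\fh^\perp$.

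\subsection{Structure of $X$}
The ring of functions on $X$ is a multiplicity-free sum
$$
\BC[X]=\bigoplus_{\chi\in\Xi^+}\BC[X]_\chi
$$
over a finitely generated semigroup $\Xi^+$ of dominant weights. Let $\cha\subset\ft^*$ be the span of $\Xi^+$, and $\chA\subset\chT$ the corresponding torus. Its character lattice is the image of
$$
q:\Lambda\to\on{Hom}(\BZ\Xi^+,\BZ).
$$
Let $M\subset G$ be the standard Levi subgroup whose coroots are those in $\ker q$.

Consider the weights $\chi+\chi'-\chi''$ such that $\BC[X]_{\chi''}\subset\BC[X]_\chi\BC[X]_{\chi'}$. The cone they span is generated by a linearly independent set $\Sigma$ of \emph{spherical roots}, which we normalize to be primitive in the root lattice. The \emph{valuation cone} $\CV$, defined by $\langle\gamma,\theta\rangle\leq 0$ for $\gamma\in\Sigma$, is a chamber for the little Weyl group $W_X$ \cite{Br,Kn2}.

\begin{thm}\label{knop}
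(1) \cite{Kn1} The quotient $\fc_X=\fh^\perp/\!/H$ is the affine space $\cha/W_X$, compatibly with its map to $\fc=\ft^*/W$. The quotient map $\pi:\fh^\perp\to\fc_X$ is flat.

(2) \cite{Kn1} A general $H$-orbit in $\fh^\perp$ is closed. Its stabilizer is conjugate in $G$ to the common kernel $M_0\subset M$ of the characters in $\Xi^+$.

(3) \cite{Ak,KnS} If $M=T$, every spherical root is of the form $\alpha_i$, or $\alpha_i+\alpha_j$ with $i\neq j$.
\end{thm}

Part (3) is read off from the classification in rank one, where every other spherical root forces $M\neq T$.

The next formula uses a comparison of weights familiar from Benoist--Kobayashi \cite{BK}. For $M$-dominant $\lambda$, its right hand side is the shift $\langle 2\rho_M,\lambda\rangle$ which appears in the main theorem of \cite{GN1}.

\begin{lem}\label{dimformula}
Every $\lambda\in\ker q$ is conjugate to a cocharacter $\lambda'$ of $H$ such that
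$$
2\dim\Gr_H^{\lambda'}-\dim\Gr_G^\lambda=\dim\Gr_M^\lambda .
$$
\end{lem}

\begin{proof}
The coweight $\lambda$ takes values in $M_0$, which we identify with a general stabilizer in $H$. As $M_0$-modules, $\fg\simeq\fh\oplus\fh^\perp$, and $\fh^\perp$ is the sum of $\fh/\fm_0$ and a trivial module. It remains to recall that $\dim\Gr_G^\lambda$ is half the sum of the absolute values of the weights of $\lambda$ on $\fg$, and similarly for $H$ and $M$.
\end{proof}

\subsection{Convolution}
The \emph{type} of a loop $x\in X(\CK)$ is the element $\theta\in\CV$ defined by
$$
\langle\chi,\theta\rangle=\min\{\on{val}f(x):f\in\BC[X]_\chi\}.
$$
By Luna--Vust \cite{LV}, it determines the $G(\CO)$-orbit of $x$.

Let $Z_I$ be the ind-stack which classifies a point of $C^I$, a $G$-bundle, and a section of the associated $X$-bundle away from the marked points. Hecke functors act on sheaves on $Z_I$ by modifications at the marked points. Let $\delta_I$ be the constant perverse sheaf on the closed substack $\Bun_H\times C^I$. When $I$ has one element, we omit it from the notation. We then write $Z^\theta\subset Z$ for the stratum where the pole has type $\theta$, and $\IC^\theta$ for its intersection cohomology sheaf. Thus $\delta=\IC^0$.

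\begin{thm}\label{gn}\cite{GN2}
There is a connected reductive subgroup $\chH\subset\chG$ with maximal torus $\chA$ and the following properties.

(1) For $V\in\Rep(\chG)$, the complex $H_V(\delta)$ is a direct sum of shifts of sheaves $\IC^\theta$. The set $\Lambda_X^+\subset\CV$ of types which occur is the set of dominant weights of $\chH$, for a suitable Borel subgroup.

(2) There are functors from $\Rep(\chH^I)$ to perverse sheaves on $Z_I$, compatible with adding and fusing marked points. They take the restriction of $V\in\Rep(\chG^I)$ to the sum of the perverse cohomology sheaves of $H_V(\delta_I)$, naturally in $V$ and compatibly with fusion. For one marked point, they take the irreducible representation of highest weight $\theta$ to $\IC^\theta$.
\end{thm}

Let $\theta,\theta'$ be types, and suppose that points of $Z^\theta$ have modifications of coweight $\lambda$ lying in $Z^{\theta'}$. Consider the resulting correspondence between the two strata. Let $d$ and $d'$ be the dimensions of its fibers over $Z^\theta$ and $Z^{\theta'}$, and put
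$$
e(\theta,\lambda,\theta')=d+d'-\dim\Gr_G^\lambda .
$$

\begin{lem}\label{stalk}
The stalks of $H_{V^\lambda}(\IC^\theta)$ on $Z^{\theta'}$ are nonzero in degree $k=e(\theta,\lambda,\theta')-\dim Z^{\theta'}$.
\end{lem}

\begin{proof}
Each stratum classifies $H$-bundles with level structure for a subgroup of $H(\CK)$ commensurable with $H(\CO)$, and so is smooth and equidimensional. Hence $\dim Z^\theta+d=\dim Z^{\theta'}+d'$. In other words $k=2d'-w$, where $w=\dim Z^\theta+\dim\Gr_G^\lambda$.

The stalk is the cohomology of a projective variety $F$ with coefficients in the restriction $\CG$ of a pure Hodge module of weight $w$. We may take $F$ to be the support of $\CG$. The fiber of the correspondence is an open subset $F^\circ\subset F$ of dimension $d'$, on which $\CG=\BC[w]$. Thus $H_c^k(F^\circ,\CG)$ is nonzero and pure of weight $w+k$. The group $H^{k-1}(F\setminus F^\circ,\CG)$ has weights at most $w+k-1$. So $H^k_c(F^\circ,\CG)$ injects into $H^k(F,\CG)$.
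\end{proof}

We call $X$ \emph{tempered} if $H_V(\delta)$ is perverse for all $V$.

\begin{prop}\label{tempered}
(1) If $X$ is not tempered, then $\chH$ lies in a proper Levi subgroup of $\chG$, and some $H_V(\delta)$ has a direct summand $\delta[m]$ with $m\neq 0$.

(2) If $X$ is tempered, $\theta\in\Lambda_X^+$, and $e(\theta,\lambda,\theta')\geq 0$, then $\theta'\in\Lambda_X^+$.

(3) If $X$ is tempered, then $M=T$, and $(V^\lambda)^{\chH}\neq 0$ for all $\lambda\in\ker q$.
\end{prop}

\begin{proof}
(1) Perverse degree is additive under fusion. So it defines a nontrivial cocharacter $\nu$ of $\chG$ which centralizes $\chH$, and this gives the first assertion. Since $H_V(\delta)$ and the sheaves $\IC^\theta$ are self-dual, opposite weight spaces of $\nu$ in $V$ are isomorphic as $\chH$-modules. Hence $\nu$ does not factor through $\chH$. It therefore acts nontrivially on $\BC[\chG/\chH]=\bigoplus V^*\otimes V^\chH$ by right translation, which gives the second assertion.

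(2) The complex $H_{V^\lambda}(\IC^\theta)$ is a summand of some $H_V(\delta)$, so it is a direct sum of unshifted intersection cohomology sheaves of strata. By Lemma~\ref{stalk}, the stratum $Z^{\theta'}$ is one of these.

(3) For $\lambda\in\ker q$, Lemma~\ref{dimformula} gives $e(0,\lambda,0)\geq\dim\Gr_M^\lambda$. If $\lambda$ were a coroot of $M$, Lemma~\ref{stalk} would contradict perversity. So $M=T$. The argument of (2) shows that $\delta$ is a summand of $H_{V^\lambda}(\delta)$.
\end{proof}

\subsection{Weyl group}
We need the following case of an expectation of \cite{GN2}. The proof follows the idea, central to \cite{SV}, that $X$ looks horospherical far from the walls of $\CV$.

\begin{prop}\label{weyl}
If $X$ is tempered, the Weyl group of $\chH$ is $W_X$.
\end{prop}

\begin{proof}
Fix $\mu\in\Lambda$. We claim that $e(\theta,\mu,\theta-q(\mu))\geq 0$ when $\theta$ is far enough from the walls of $\CV$.

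Let $x$ be a loop of type $\theta$. For $f\in\BC[X]_\chi$, put $x'(f)=t^{-\langle\chi,\theta\rangle}f(x)\in\CO$. Let $X_0$ be the horospherical degeneration of $X$. Its ring of functions is $\BC[X]$, with only the highest component of each product retained. Given $m$, if $\theta$ is far from the walls, then $x'$ is multiplicative modulo $t^m$ for this product. So it defines a point of $X_0(\CO/t^m)$. Modulo $t$, it vanishes on none of the $\BC[X]_\chi$, and hence it lies in the open orbit. After translating $x$ by $G(\CO)$, we may assume that $x'$ is congruent modulo $t^m$ to a constant point $x_0$ of the open orbit fixed by $U^-$.

Types are determined by finitely many $\chi$. So if $m$ is large in terms of $\mu$, then for all $k\in G(\CO)t^\mu G(\CO)$, the type of $kx$ is the sum of $\theta$ and the type of $kx_0$. The latter is $-q(\mu)$ when $k\in G(\CO)t^\mu U^-(\CK)$. The dimension formula of Mirkovi\'c--Vilonen \cite{MV} now gives
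$$
d\geq\tfrac12\dim\Gr_G^\mu+\langle\rho,\mu\rangle .
$$
The same argument for $\theta-q(\mu)$ and $-\mu$ gives $d'\geq\frac12\dim\Gr_G^\mu-\langle\rho,\mu\rangle$. This proves the claim.

Let $\mu$ run through a finite symmetric set of generators of $\Lambda$. Any two points of $q(\Lambda)\cap\CV$ very far from the walls are joined by a sequence of steps $q(\mu)$ which stays far from the walls. The set $\Lambda^+_X$ spans a cone of full dimension, so it contains one such point. By Proposition~\ref{tempered}(2), it contains all of them. Thus $\CV$ is a Weyl chamber of $\chH$. Both Weyl groups preserve a $W$-invariant form, so both are generated by the orthogonal reflections in the walls of $\CV$.
\end{proof}

\subsection{Roots}\label{sroots}
Suppose $X$ is tempered. By Proposition~\ref{weyl}, the simple coroots of $\chH$ may be taken to be $m_\gamma\gamma$, for $\gamma\in\Sigma$ and positive integers $m_\gamma$. Let $\fs_\gamma\subset\check\fh$ be the corresponding copies of $\fsl_2$. Since $M=T$, the space $\cha$ contains a regular dominant weight. In particular, $W_X$ lifts uniquely to a subgroup of $W$.

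\begin{lem}\label{types}
Each $\gamma\in\Sigma$ is of one of the following types.

(a) $\gamma$ is a root of $G$, $m_\gamma=1$, and $\fs_\gamma$ is a root subalgebra $\fsl_2$ of $\check\fg$.

(b) $\gamma=\alpha_i+\alpha_j$ with $i,j$ not adjacent, $m_\gamma=1$, and $\fs_\gamma$ is principal in the corresponding $\fsl_2\times\fsl_2$.

(c) $\gamma=\alpha_i+\alpha_j$ with $i,j$ joined by a simple bond, $m_\gamma=2$, and $\fs_\gamma$ is principal in the corresponding $\fsl_3$.

In cases (b) and (c), $\chal_i-\chal_j$ vanishes on $\cha$.
\end{lem}

\begin{proof}
Let $\cha_\gamma\subset\cha$ be the orthogonal complement of $\gamma$, and let $\fl$ be the derived algebra of its centralizer in $\check\fg$. Then $\fs_\gamma\subset\fl$. A regular dominant weight in $\cha$ is congruent modulo $\cha_\gamma$ to a positive multiple of $\gamma$. So every positive root of $\fl$ is positive on $\gamma$. Hence $\gamma$ is a combination of all the simple coroots of $\fl$ with strictly positive coefficients.

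These coroots are positive roots of $G$. By Theorem~\ref{knop}(3), either $\fl$ has rank one, which gives (a), or $\gamma=\alpha_i+\alpha_j$ and $\fl$ is the standard subalgebra for $\{i,j\}$. In the second case, positivity on $\gamma$ rules out a multiple bond. Then $\chal_i-\chal_j$ vanishes on $\gamma$ and on $\cha_\gamma$. The labels of a weighted Dynkin diagram are at most $2$. This leaves (b), (c), and the subalgebra of the highest root of $\fsl_3$, which falls under (a).
\end{proof}

\begin{prop}\label{structure}
Suppose $\chH$ lies in no proper Levi subgroup of $\chG$. Then $X$ is tempered, $\chH$ is semisimple and simply connected with Weyl group $W_X$, and $W_X$ fixes no nonzero vector of $\ft^*$. Moreover, type (c) does not occur.
\end{prop}

So in this case $\chH$ has the root datum predicted in \cite{SV,KnS}.

\begin{proof}
Clearly $\chH$ is semisimple, and $X$ is tempered by Proposition~\ref{tempered}(1). Every simple root lies in the support of some $\gamma\in\Sigma$, since the $\fs_\gamma$ generate $\check\fh$.

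\medskip\noindent{\em Step 1.}
Suppose type (c) occurs. Choose a longest subdiagram
$$
i_k,\dots,i_1,j_1,\dots,j_k
$$
of type $A_{2k}$ such that each $\alpha_{i_l}+\alpha_{j_l}$ is a spherical root of type (b) or (c). The coweights $\epsilon_l=\chal_{i_l}-\chal_{j_l}$ vanish on $\cha$. We claim that this path is a whole component of the Dynkin diagram.

If not, some vertex $u$ off the path is adjacent to exactly one vertex on it, say $i_l$. Then $\alpha_u$ pairs negatively with $\epsilon_l$ and trivially with the other $\epsilon_{l'}$. A spherical root involving $u$ must be $\alpha_u+\alpha_v$, where $\alpha_v$ has the opposite pairings. The vertex $v$ is not on the path. Indeed, for $k=1$ this would require a triple bond at $u$, and for $k>1$ each vertex of the path pairs nontrivially with at least two of the $\epsilon_{l'}$. So $v$ is adjacent to $j_l$.

A connected Dynkin diagram has at most one branch point, so $l=k$. The spherical root $\alpha_u+\alpha_v$ is of type (b). The equations
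$$
\langle\alpha_u+\alpha_v,\epsilon_k\rangle=0,\qquad
\langle\alpha_{i_k}+\alpha_{j_k},\chal_u-\chal_v\rangle=0
$$
show that the two new bonds have the same multiplicity, and so both are simple. This contradicts the maximality of $k$, and proves the claim.

Thus $\chG$ has a factor $\on{SL}_{2k+1}$, and $\check\fh$ contains a regular nilpotent element of this factor. Since $\chH$ is reductive, it has no invariants in the standard representation. But the middle weight of that representation is a rational combination of the $\epsilon_l$, and so lies in $\ker q$. This contradicts Proposition~\ref{tempered}(3).

\medskip\noindent{\em Step 2.}
In type (a), the reflection of $W_X$ in $\gamma$ lifts to the root reflection in $W$. In type (b), it lifts to $s_is_j$. In both cases, its fixed vectors in $\ft^*$ centralize $\fs_\gamma$. So a vector fixed by $W_X$ centralizes $\chH$, and must be zero.

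\medskip\noindent{\em Step 3.}
Form the graph on the simple roots with an edge $\{i,j\}$ for each $\alpha_i+\alpha_j\in\Sigma$. Suppose that $\{i,j\}$ is of type (b), and that $\{i,k\}$ is another edge. Pairing $\alpha_i+\alpha_k$ with $\chal_i-\chal_j$ gives $\langle\alpha_k,\chal_i\rangle\leq-2$. So $\{i,k\}$ is a multiple bond of the Dynkin diagram, with short end $i$.

A cycle in the graph would contain an edge of type (b). Removing all such edges from it would leave a path in the Dynkin diagram joining two distinct short ends of multiple bonds, which is impossible. So the graph is a forest. Therefore the matrix expressing $\Sigma$ in the simple roots is totally unimodular, and $\Sigma$ spans a saturated sublattice of the root lattice. This says that $\chH$ is simply connected.
\end{proof}

\section{Higgs bundles}

For a reduced effective divisor $D$, let $\Higgs_D$ be the stack of pairs $(P,\phi)$, where $P\in\Bun_G$ and $\phi\in H^0(C,\fg_P^*\otimes\Omega(D))$. Let $\CA_D$ be its Hitchin base. For $D=0$, we have the Hitchin map
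$$
h:T^*\Bun_G\to\CA\simeq\BA^N.
$$
The stack $T^*\Bun_G$ is a local complete intersection of dimension $2N$, and $h$ is flat \cite{BD}.

\subsection{Elliptic locus}\label{sell}
A point of $\CA_D$ is \emph{elliptic} if it is generically regular semisimple on $C$, and the monodromy group of its cameral cover fixes no nonzero vector of $\ft^*$. The second condition says that the point does not come from a proper Levi subgroup. Elliptic points form an open conic subset, denoted $\Ael$ when $D=0$. We call a Higgs bundle elliptic if its image is. We call a complex of D-modules \emph{negligible} if its singular support contains no elliptic Higgs bundle.

An elliptic Higgs field preserves no proper parabolic reduction, and so is stable. By \cite{Fa}, the stack $h^{-1}(\Ael)$ has finite stabilizers, and its coarse moduli space is proper over $\Ael$. A negative power of $\det R\Gamma(C,\fg_P)$ descends to a relatively ample line bundle on this space.

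\subsection{Finiteness}
The following uses an observation of Drinfeld--Gaitsgory \cite{DG2}.

\begin{lem}\label{hn}
A point $(P,\phi)\in T^*\Bun_G$ has Harder--Narasimhan type $\leq\tau$ as a Higgs bundle if and only if $P$ lies in the truncation $\Bun_G^{\leq\tau}$. In particular, all elliptic points of $T^*\Bun_G$ lie over every truncation.
\end{lem}

\begin{proof}
In both cases, the condition bounds the degrees of reductions to maximal parabolic subgroups, which for Higgs bundles are required to be preserved by $\phi$. This gives one direction.

Conversely, let $P$ have type $\lambda\not\leq\tau$. Write $\lambda-\tau=\beta_+-\beta_-$, where $\beta_\pm$ are nonnegative combinations of simple coroots with disjoint supports. Then $(\beta_+,\lambda-\tau)>0$. So for some $i$ in the support of $\beta_+$, we have $\langle\alpha_i,\lambda\rangle>\langle\alpha_i,\tau\rangle\geq 2g-2$. The canonical reduction of $P$ induces a reduction to the $i$-th maximal parabolic subgroup, whose degree exceeds the bound. The quotient of $\fg_P$ by the corresponding parabolic subbundle has all slopes less than $2-2g$. Hence every Higgs field preserves this reduction.
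\end{proof}

\begin{prop}\label{finite}
Let $\CU'$ be a truncation, $S$ a smooth affine variety, and $\CG$ a coherent sheaf on $S\times T^*\CU'$. Then the total cohomology of $\CG$ is finitely generated over $\BC[S\times\CA]$.
\end{prop}

\begin{proof}
Write $\CU'=\Bun_G^{\leq\tau}$. By Lemma~\ref{hn}, $T^*\CU'$ is closed in the stack $\Higgs_D^{\leq\tau}$ of Higgs bundles of type $\leq\tau$. This stack is smooth when $\deg D$ is large. Indeed, the obstruction space is dual to the space of sections of $\fg_P(-D)$ commuting with $\phi$. Such a section spans a $\phi$-invariant subsheaf of $\fg_P$ of slope $\deg D$, whereas these slopes are bounded in terms of $\tau$.

The Harder--Narasimhan strata form a finite $\Theta$-stratification of $\Higgs_D^{\leq\tau}$ \cite{HZ}. The center of a stratum is a stack of semistable Higgs bundles of fixed degree for a Levi subgroup. It has a good moduli space which is proper over the Hitchin base of the Levi subgroup \cite{Fa,AHH}, and so over $\CA_D$. Thus the assertion holds for coherent complexes on the product of $S$ with a center.

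We conclude by the weight argument of Teleman \cite{Te}, as in \cite[Proposition 3.3.2]{KP}. Regard $\CG$ as a perfect complex on $S\times\Higgs_D^{\leq\tau}$. Let $\CS$ be a stratum, with center $\CZ$ and normal bundle $\CN$. The local cohomology of $\CG$ along $\CS$ has a convergent filtration whose graded pieces are shifts of
$$
R\Gamma\bigl(\CZ,(\CG\otimes\det\CN\otimes\Sym^j\CN\otimes\Sym^kL_{\CS/\CZ})|_\CZ\bigr),\qquad j,k\geq 0.
$$
The canonical $\Gm$ acts on $\CN|_\CZ$ and on the cotangent complex $L_{\CS/\CZ}|_\CZ$ with nonzero weights, all of one sign. Only weight zero contributes to cohomology, so only finitely many pieces are nonzero.
\end{proof}

\section{Maps}

Let $\CL_D$ be the stack of pairs $(P_H,\phi)$, where $P_H\in\Bun_H$ and $\phi\in H^0(C,\fh^\perp_{P_H}\otimes\Omega(D))$. For $D=0$, this is Gaiotto's Lagrangian $\CL$ (see \cite{GR}). Let $\CA_X$ be the space of sections of the $\Omega$-twist of $\fc_X$. We have a commutative diagram
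$$
\begin{array}{ccc}
\CL & \stackrel{\fr}{\to} & T^*\Bun_G\\
\fs\downarrow & & \downarrow h\\
\CA_X & \to & \CA .
\end{array}
$$
The bottom map is finite, since it is homogeneous and only $0$ maps to $0$.

\subsection{The map $\fr:\CL_D\to\Higgs_D$}

\begin{prop}\label{rfinite}
The map $\fr$ is finite over the elliptic locus.
\end{prop}

\begin{proof}
The fiber of $\fr$ over $(P,\phi)$ consists of the sections $s$ of the associated $X$-bundle such that $(s,\phi)$ takes values in the closed subvariety $T^*X\subset X\times\fg^*$. So $\fr$ is affine and of finite type, and it suffices to check the valuative criterion.

Let $(P,\phi)$ be a family over $\CO$ with elliptic special fiber, and $s$ such a section over $\CK$. Since $X$ is affine and $C_\CO$ is regular, we need only extend $s$ over the completed local ring $R$ of $C_\CO$ at the generic point of its special fiber.

Trivialize $P$ and $\Omega(D)$ over $R$. The centralizer of $\phi$ is a torus $T_\phi$ over $R$. It is split by an unramified extension $R'$, whose Galois group $\Gamma$ is the monodromy group of the special fiber. Let $F\subset X_R$ be the fiber of $T^*X\to\fg^*$ over $\phi$. Since $\phi$ is regular semisimple, the ring of $T_\phi$-invariant functions on $F$ is $R\otimes_{\BC[\fc]}\BC[\fc_X]$. By Theorem~\ref{knop}(1), this ring is finite over $R$.

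The ring $R'[F]$ is spanned by eigenfunctions $f$ of $T_\phi$. The weight of $\prod_{\gamma\in\Gamma}\gamma(f)$ is fixed by $\Gamma$, and so is zero. Therefore the value of this product at $s$ is integral. This value is the norm of $f(s)$, so $f(s)$ is integral as well. Hence $s\in F(R)$.
\end{proof}

\subsection{The map $\fp:\Bun_H\to\Bun_G$}
Since $X$ is affine, $\fp$ is affine and of finite type. Define the \emph{period sheaf}
$$
\CP=\fp_!\BC[\dim\Bun_H].
$$
Up to a shift, $\Per_H(\sigma)=\RHom(\CP,\CF_\sigma)$.

\begin{prop}\label{cc}
The perverse cohomology sheaves of $\CP$ and $\BD\CP$ in nonzero degrees are negligible. Over $\Ael$, the stack $\CL$ has pure dimension $N$, and the perverse cohomology sheaves in degree zero have characteristic cycle $\fr_*[\CL]$.
\end{prop}

\begin{proof}
By Lemma~\ref{hn}, we may work over $\CU$. Let $Y$ classify bundles in $\CU$ with a trivialization along $D$, and put $Y_H=Y\times_{\Bun_G}\Bun_H$. For $D$ large, $Y$ is a smooth variety, and evaluation of sections along $D$ is a closed embedding $Y_H\subset Y\times X^D$. To see the latter, embed $X$ in a representation $E$, and take $D$ so large that $H^0(C,E_P(-D))=0$ for all $P\in\CU$.

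We have $T^*Y=Y\times_{\Bun_G}\Higgs_D$. The conormal bundle of $Y_H$ is $Y\times_{\Bun_G}\CL_D$. Its projection to $T^*Y$ is induced by $\fr$, and its projection to $T^*X^D$ is given by the residues of $\phi$.

Choose a smooth compactification $\overline X$ of $X^D$ whose boundary is a divisor. Let $j:Y\times X^D\to Y\times\overline X$ be the inclusion, and $\CG$ the constant perverse sheaf on $Y_H$. By \cite[Theorem 3.2]{Gi}, the characteristic cycles of $j_!\CG$ and $j_*\CG$ are both equal to the limit as $s\to0$ of the translates of the conormal bundle by $s\,d\log f$, where $f$ is a local equation of the boundary. These translations do not change the component in $T^*Y$. By Proposition~\ref{rfinite}, the limit has no point over the boundary whose component in $T^*Y$ is elliptic.

Now push forward along the proper projection to $Y$. The cone of $j_!\CG\to j_*\CG$ is supported on the boundary, so the cone of $\CP\to\BD\CP$ is negligible \cite[Proposition 5.4.4]{KS}. Since $\fp$ is affine, $\CP$ lies in perverse degrees $\geq 0$, and $\BD\CP$ in perverse degrees $\leq 0$. This proves the first assertion.

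By \cite[Proposition 9.4.2]{KS}, the characteristic cycle over the elliptic locus is obtained by intersecting the conormal bundle with $T^*Y\times X^D$ and pushing forward. The intersection is $Y\times_{\Bun_G}\CL$. It is finite over its isotropic image in $T^*Y$, and so has the expected dimension. It is therefore a local complete intersection, and its fundamental cycle is the intersection cycle.
\end{proof}

\subsection{The map $\fs:\CL\to\CA_X$}

\begin{prop}\label{dominant}
The map $\fs$ is dominant.
\end{prop}

\begin{proof}
We first show that $\pi:\fh^\perp\to\fc_X$ is smooth in codimension one. A prime divisor $E$ in its critical locus would be $H$-stable, and so would be defined by a semi-invariant $f$. If $f$ is invariant, put $u=f$. Otherwise, put $u=f\bar f$, where the bar is conjugation for a real structure on $\fh^\perp$ preserved by a maximal compact subgroup of $H$. The characters of $f$ and $\bar f$ are then inverse and distinct.

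In both cases, $u$ is an invariant which vanishes to order one along $E$. Since $\pi$ is flat, $E$ dominates a divisor in $\fc_X$. At a general point of $E$, the differential $d\pi$ maps the tangent space of $E$ onto that of this divisor. Since $du\neq0$ there, $d\pi$ is surjective. This is a contradiction.

Take $P_H$ trivial and $\phi\in\fh^\perp\otimes H^0(C,\Omega)$ general. Since $\Omega$ is globally generated, $\phi$ avoids the critical locus of $\pi$. The obstruction to the smoothness of $\fs$ at this point lies in $\mathbb H^1$ of the complex
$$
\fh\otimes\CO_C\to\ker(d\pi)_\phi,
$$
placed in degrees $-1$ and $0$. On a curve, this group is $H^1$ of the cokernel. The general fiber of $\pi$ is a single orbit, so the cokernel is torsion. Thus $\fs$ is smooth at $(P_H,\phi)$.
\end{proof}

\begin{prop}\label{image}
Suppose $\chH$ lies in no proper Levi subgroup. Then $h(\fr(\CL))\cap\Ael$ is an irreducible closed subset of $\Ael$ of dimension $(g-1)\dim\chH$.
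\end{prop}

\begin{proof}
By Proposition~\ref{structure}, the degrees $e_i$ of $W_X$ are those of the semisimple group $\chH$. So
$$
\dim\CA_X=\sum_i\dim H^0(C,\Omega^{e_i})=(g-1)\sum_i(2e_i-1)=(g-1)\dim\chH .
$$
A general point of $\CA_X$ defines a ramified $W_X$-cover of $C$, which is smooth by Bertini's theorem. The direct image of its structure sheaf is the sum of $\CO_C$ and negative powers of $\Omega$, so the cover is connected. Hence its monodromy group is $W_X$. Since $\cha$ contains regular elements and $(\ft^*)^{W_X}=0$, the image of the point in $\CA$ is elliptic. Now apply Propositions~\ref{rfinite} and~\ref{dominant}.
\end{proof}

\section{Differential operators}

This section does not involve $H$.

\subsection{Commuting operators}\label{scomm}
Choose homogeneous coordinates $a_1,\dots,a_N$ on $\CA$. For $n\geq0$, let $\CE$ be the vector bundle on $C^n\times\Bun_G$ whose fiber at $(x,P)$ is
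$$
\omega^{1/2}\otimes\fg_{P,x_1}\otimes\dots\otimes\fg_{P,x_n}.
$$
The points $x_i$ are allowed to coincide. Let $\CD\otimes\CE^*$ be the family of induced D-modules on $\Bun_G$, with the order filtration.

\begin{thm}\label{bd}\cite{FF,BD}
Let $y\in C$, and put $S=(C\setminus y)^n$.

(1) Over $S$, there are commuting $\CO_S$-linear endomorphisms $z_1,\dots,z_N$ of $\CD\otimes\CE^*$, such that $z_j$ has order $\deg a_j$ and symbol $a_j\cdot\on{id}$.

(2) For $x\in S$ and $V\in\Rep(\chG)$, there is an isomorphism
$$
H_{V,y}(\CD\otimes\CE_x^*)\simeq V\otimes(\CD\otimes\CE_x^*)
$$
which commutes with the $z_j$.
\end{thm}

In \cite{BD} this is stated for $n=0$, but the construction is local at $y$. The bundles $\fg_{P,x_i}$ are equivariant for the loop group at $y$. So $\CD\otimes\CE^*$ is a localization of the critical level vacuum module at $y$, and this localization commutes with Hecke functors at $y$. The $z_j$ are elements of the Feigin--Frenkel center whose symbols restrict to the $a_j$. Part (2) is the localization of the Hecke property of the vacuum module, in which the eigenvalue is a free module over the center.

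For $x\in S$ and $u\in\BC^N$, let $\CB_{x,u}$ be the Koszul complex of the operators $z_j-u_j$ on $\CD\otimes\CE_x^*$. Since $h$ is flat, it is a single holonomic D-module, with singular support $h^{-1}(0)$. Its restriction to any truncation is compact, and
\begin{equation}\label{hecke}
H_{V,y}(\CB_{x,u})\simeq V\otimes\CB_{x,u}.
\end{equation}

Let $\CM$ be a coherent D-module on a truncation $\CU'$. Choose a good filtration, with Rees module $\CM_\hbar$. Let $\CR(\CM)$ be the direct image of $\CE\otimes\CM_\hbar$ to $C^n$. It is a complex of graded $\CO_{C^n}[\hbar]$-modules, equivariant for the symmetric group $\mathfrak S_n$.

The complex $\CR(\CM)$ computes $\RHom$ from the Rees module of $\CD\otimes\CE^*$ to $\CM_\hbar$. So over $S$, it carries an action of $\BC[z_1,\dots,z_N]$. We identify the spectrum of this ring with $\CA$.

\begin{lem}\label{rees}
Over $S$, the complex $\CR(\CM)$ is a $\Gm$-equivariant perfect complex on $S\times\CA\times\BA^1$. Its derived fibers are
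\begin{align*}
\CR(\CM)_{(x,u,1)}&=\RHom_{\CU'}(\CB_{x,u},\CM)[N],\\
\CR(\CM)_{(x,a,0)}&=R\Gamma\bigl(T^*\CU',\ \CE_x\otimes\gr\CM\otimes^L_{\BC[\CA]}\BC_a\bigr).
\end{align*}
\end{lem}

\begin{proof}
The formulas follow from the self-duality of the Koszul complex and the description of the symbols. By Proposition~\ref{finite}, the derived restriction to $\hbar=0$ has finitely generated total cohomology. The grading is bounded below, so by Nakayama's lemma the same is true of $\CR(\CM)$. The base is smooth, so the complex is perfect.
\end{proof}

\subsection{Test modules}

\begin{prop}\label{test}
Let $\CM$ be a bounded holonomic complex on $\CU$ whose cohomology modules $\CM^i$ are negligible for $i\neq0$. Let $\CA'$ be an irreducible component of $h(\on{SS}\CM)\cap\Ael$, of codimension $c$ in $\CA$. Then there is a module $\CB=\CB_{x,u}$, for some $n$ and $y$, such that

(1) $\RHom_\CU(\CB,\CM)$ is nonzero and lies in degrees $[N-c,N+c]$;

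(2) $\BD\CB$ is cuspidal.
\end{prop}

\begin{proof}
Put $\CR=\CR(\CM^0)$, and let $\eta$ be the generic point of $\CA'$.

\medskip\noindent{\em Step 1.}
We first find $n$ for which $\CR$ is not $\hbar$-torsion over $\eta$.

Consider the Bockstein spectral sequence of $\hbar$ acting on $\CR$. Its first page $E_1=H^*(\CR/\hbar)$ is an $\mathfrak S_n$-equivariant coherent sheaf on $C^n\times\CA$, and its differentials are equivariant. They are also $\BC[\CA]$-linear, since the open sets $(C\setminus y)^n$ cover $C^n$, and over each of them the $a_j$ lift to the $z_j$. By Lemma~\ref{rees}, the sequence stabilizes at a finite page, with limit
$$
E_\infty=\bigl(H^*(\CR)/\hbar\text{-torsion}\bigr)/\hbar .
$$
We claim that for some $n$, the support of $E_\infty$ meets $C^n\times\eta$.

Choose a line bundle $L$ on $C$ such that $\fg_P\otimes L$ is globally generated and has no $H^1$ for all $P\in\CU$. Let $\CW$ be the vector bundle on $\CU$ with fibers $H^0(C,\fg_P\otimes L)$. Let $\CG$ be the localization of $\omega^{1/2}\otimes\gr\CM^0$ at $\eta$. It is a nonzero coherent sheaf on a thickening of $h^{-1}(\eta)$. We compute Euler characteristics using lengths over the local ring $\CO_{\CA,\eta}$.

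For a partition $\mu$ of $n$, consider the Euler characteristic of the multiplicity space of $\mu$ in $R\Gamma(C^n,E_r\otimes L^{\boxtimes n})_\eta$, with signs given by total degree. It is independent of $r$. For $r=1$, it equals $\chi(\CG\otimes\mathbb S_\mu\CW)$ by the K\"unneth formula, where $\mathbb S_\mu$ is the Schur functor. If the claim failed, these numbers would vanish for all partitions $\mu$. We would then have
$$
\chi\bigl(\CG\otimes\CW^{\otimes m}\otimes(\det\CW)^k\bigr)=0\qquad\text{for all }m,k\geq0 .
$$

Restrict $k$ to multiples of an integer for which the power of $\det\CW$ descends to the coarse moduli space. The left hand side is then a polynomial in $k$, and so it vanishes for negative $k$ too. By the ampleness recalled in Section~\ref{sell}, the direct image of $\CG\otimes\CW^{\otimes m}$ to the coarse space is zero for all $m$. Since $G$ is adjoint, the finite stabilizers act faithfully on $\CW$. So each of their irreducible representations occurs in some $\CW^{\otimes m}$. Hence $\CG=0$, and this contradiction proves the claim.

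\medskip\noindent{\em Step 2.}
Fix such an $n$. Let $a$ be a general closed point of $\CA'$. Choose $x^0\in C^n$ with $(x^0,a)$ in the support of $E_\infty$, and choose $y$ with $x^0\in S$. By the formula for $E_\infty$, the point
$$
p=(x^0,a,0)\in S\times\CA\times\BA^1
$$
lies on an irreducible component $\CY$ of the support of $\CR$ which is not contained in $\{\hbar=0\}$.

Over a neighborhood of $a$, the sheaf $\gr\CM^0$ has a finite filtration whose quotients are flat over $\CA'$, by generic flatness. Since $\CA'$ is smooth of codimension $c$ at $a$, the complex $\gr\CM^0\otimes^L\BC_a$ lies in degrees $[-c,0]$. The singular support of $\CM^0$ has dimension $N$, so its fiber over $a$ has dimension at most $c$. This fiber has finite stabilizers and a proper coarse space, so its coherent cohomological dimension is at most $c$. By Lemma~\ref{rees}, the fiber $\CR_p$ lies in degrees $[-c,c]$. The same then holds for all fibers in a $\Gm$-invariant neighborhood of $p$.

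If $\CM'$ is a negligible coherent D-module on any truncation, then $\CR(\CM')_p=0$. So $\CR(\CM')$ vanishes on a $\Gm$-invariant neighborhood of $p$. We apply this to the following countable collection of modules.

\begin{enumerate}
\item[(i)] The modules $\CM^i$ for $i\neq0$.
\item[(ii)] For each member $\CU'\supset\CU$ of an exhausting sequence of truncations, a countable set of coherent generators for the category of D-modules supported on $\CU'\setminus\CU$.
\end{enumerate}
The sets in (ii) exist since $\CU'$ is a quotient of a quasi-projective variety by a linear group. Their members are negligible by Lemma~\ref{hn}.

Countably many nonempty open subsets of the irreducible complex variety $\CY$ have a common point. So all of the above neighborhoods contain a point of $\CY$ with $\hbar\neq0$, which we may rescale to $(x,u,1)$. Put $\CB=\CB_{x,u}$. Then (1) follows from Lemma~\ref{rees} and the vanishing for (i).

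\medskip\noindent{\em Step 3.}
Since $\CB|_{\CU'}$ is compact, the vanishing for (ii) shows that it is left orthogonal to all D-modules supported on $\CU'\setminus\CU$. So the stalks of $\CB$ vanish outside $\CU$. We deduce (2) by the usual argument that a compactly supported Hecke-finite function is cuspidal (see \cite{La}).

Let $Q$ be a maximal parabolic subgroup with Levi quotient $L_Q$. Let $\ConT^k$ be $*$-pullback to $\Bun_Q$ followed by $!$-pushforward to $\Bun_{L_Q}$, over the components where the bundle of nilpotent radicals has degree $k$. For large $k$, these components map to the complement of $\CU$, and so $\ConT^k(\CB)=0$. Suppose there is a largest $k$ with $\ConT^k(\CB)\neq0$.

Decomposing the affine Grassmannian into the components of $\Gr_Q$ filters the constant term of $H_{V,y}(\CB)$, as in \cite{BG}. Up to shifts, the graded pieces are obtained from the constant term of $\CB$ by the Hecke functors of $L_Q$ attached to the weight spaces in $V$ of the connected center of $\check L_Q$. Choose a nontrivial irreducible $V$ for which the piece that raises the degree most, say by $l>0$, is a character of $\check L_Q$. The Hecke functor of a character is invertible. By the maximality of $k$, only this piece contributes in degree $k+l$. So $\ConT^{k+l}(H_{V,y}\CB)\neq0$, which contradicts \eqref{hecke}.

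Thus all of these constant terms of $\CB$ vanish. The Verdier dual of this statement is that $\BD\CB$ is cuspidal.
\end{proof}

\section{Periods}

\subsection{Spectral transform}

\begin{lem}\label{transform}
Let $\CM$ be a bounded coherent complex of D-modules on $\CU$. There is a complex $\widehat\CM$ on $\LSi$, bounded above and with coherent cohomology, such that
$$
\RHom_\CU(\CM,\CC)\simeq\RHom(\widehat\CM,\BL(\CC))
$$
for all cuspidal $\CC$. It is perfect over the local ring of each point. In particular, $\RHom(\CM,\CF_\sigma)$ is finite-dimensional, and it is nonzero exactly when $\sigma$ lies in the support of some $H^i(\widehat\CM)$.
\end{lem}

\begin{proof}
Restriction of cuspidal objects to $\CU$ commutes with limits and colimits. So it has a left adjoint which preserves compact objects. Composing with $\BL$ defines $\widehat\CM$, and the dual of its fiber at $\sigma$ is $\RHom(\CM,\CF_\sigma)$. If $\CM$ is compact and lies in degrees $\leq-m$, then $\widehat\CM$ is perfect with all fibers in degrees $\leq-m$. Hence $\widehat\CM$ itself lies in those degrees.

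In general, resolving $\CM$ by induced modules presents it as the colimit of a sequence of compact objects, whose successive cones lie in degrees tending to $-\infty$. So $\widehat\CM$ is bounded above with coherent cohomology. Its fibers are bounded, since
$$
\RHom_\CU(\CM,\CF_\sigma)\simeq\RHom_\CU(\BD\CF_\sigma,\BD\CM)
$$
and $\BD\CF_\sigma|_\CU$ is compact. The remaining assertions follow by taking minimal free resolutions over local rings.
\end{proof}

We write $\widehat\CP$ for the transform of $\CP|_\CU$. Up to a shift, its fibers are dual to the periods.

\subsection{Vanishing}

\begin{prop}\label{vanishing}
If $\Per_H(\sigma)\neq0$, then $\sigma$ reduces to $\chH$.
\end{prop}

\begin{proof}
For a constructible complex on $Z_I$, tensor it with the pullback of $\BD\CF_\sigma$, and take the $!$-pushforward to $C^I$. Call this functor $\Pi_I$. The projection from $Z_I$ to $C^I\times\Bun_G$ is compatible with Hecke functors. So the eigensheaf property gives isomorphisms
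\begin{equation}\label{pi}
\Pi_I(H_V(\delta_I))\simeq\Per_H(\sigma)^*\otimes V_\sigma,\qquad V\in\Rep(\chG^I),
\end{equation}
up to a shift independent of $V$. They are natural in $V$ and compatible with fusion.

Suppose $X$ is not tempered. By Proposition~\ref{tempered}(1), a nonzero shift of $\Per_H(\sigma)$ is then a direct summand of a sum of copies of $\Per_H(\sigma)$. This is impossible for a nonzero bounded complex.

So $X$ is tempered. Compose the functors of Theorem~\ref{gn}(2) with the total cohomology of $\Pi_I$. Every representation of $\chH^I$ is a summand of a representation of $\chG^I$, so by \eqref{pi} the resulting sheaves are local systems. We obtain functors
$$
\Rep(\chH^I)\to\Rep(\pi_1(C)^I),
$$
compatible with all maps of finite sets. Their value on the unit is the nonzero finite-dimensional space $H^*(\Per_H(\sigma))^*$.

By V.~Lafforgue's construction \cite[Sections 9--11]{La}, such a system defines commuting excursion operators on this space. They are indexed by functions $f$ on $\chH\backslash\chH^I/\chH$ and tuples $(\gamma_i)\in\pi_1(C)^I$. Each system of eigenvalues has the form $f((\sigma'(\gamma_i)))$ for a semisimple homomorphism $\sigma':\pi_1(C)\to\chH$. If $f$ is the restriction of a function on $\chG\backslash\chG^I/\chG$, then by \eqref{pi} the operator is the scalar $f((\sigma(\gamma_i)))$. These values determine a semisimple homomorphism up to conjugacy. So $\sigma$ is conjugate to $\sigma'$.
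\end{proof}

\subsection{Nonvanishing}
We shall use the new intersection theorem \cite{Ro} in the following form. If a complex $0\to F_l\to\dots\to F_0\to0$ of finite free modules over a noetherian local ring is not exact, then every component of its support has codimension at most $l$.

\begin{thm}\label{nonvanishing}
If an irreducible local system $\sigma$ reduces to $\chH$, then $\Per_H(\sigma)\neq0$.
\end{thm}

\begin{proof}
Since such a $\sigma$ exists, $\chH$ lies in no proper Levi subgroup. Put $c=(g-1)\dim\chG/\chH$. By Propositions~\ref{cc} and~\ref{image}, the complex $\BD\CP|_\CU$ satisfies the hypotheses of Proposition~\ref{test} with this value of $c$. Let $\CB$ be the resulting module, and put $\CT=\BL(\BD\CB)$.

The restriction of $\BD\CB$ to $\CU$ is compact, so by Theorem~\ref{glc}(2), $\BD\CB$ is a compact cuspidal object. Thus $\CT$ is perfect. By Theorem~\ref{glc}(4), it has finite support. By \eqref{hecke}, each $V_y\otimes\CT$ is a sum of copies of $\CT$. Now
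$$
\RHom(\widehat\CP,\CT)\simeq\RHom_\CU(\CP,\BD\CB)\simeq\RHom_\CU(\CB,\BD\CP).
$$
So $\RHom(\widehat\CP,V_y\otimes\CT)$ lies in degrees $[N-c,N+c]$ for all $V$, and it is nonzero when $V$ is trivial.

For a point $\xi$ in the support of $\CT$, let $R_\xi$ be the completed local ring of $\LSi$ at $\xi$. Then
$$
\RHom(\widehat\CP,V_y\otimes\CT)\simeq\bigoplus_\xi\bigl(V\otimes\RHom_{R_\xi}(\widehat\CP,\CT)\bigr)^{\on{Aut}(\xi)} .
$$
Every irreducible representation of the finite group $\on{Aut}(\xi)\subset\chG$ occurs in some $V$. So there is a point $\xi$ for which $\RHom_{R_\xi}(\widehat\CP,\CT)$ is nonzero and lies in degrees $[N-c,N+c]$.

Let $F$ be the minimal free complex over $R_\xi$ representing the dual of $\widehat\CP$, with extreme terms in degrees $i\leq i'$. Let the extreme cohomology modules of $\CT$ at $\xi$ lie in degrees $j\leq j'$. The group $H^{i'+j'}(F\otimes\CT)$ is nonzero by Nakayama's lemma. The group $H^{i+j}(F\otimes\CT)$ is also nonzero, since it contains the tensor product of $F^i$ with the socle of $H^j(\CT)$. Therefore $i'-i\leq2c$.

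By the new intersection theorem, the support of some cohomology sheaf of $\widehat\CP$ has a component $\CY\subset\LSi$ with
$$
\dim\CY\geq 2N-2c=(2g-2)\dim\chH .
$$
Every point of $\CY$ has a nonzero period. By Proposition~\ref{vanishing}, $\CY$ lies in the image of $\LS_\chH$. By Proposition~\ref{structure}, $\chH$ is semisimple and simply connected, so $\LS_\chH$ is irreducible of dimension $(2g-2)\dim\chH$. The preimage of $\LSi$ in it has finite stabilizers, and so its image is irreducible of at most this dimension. Since $\CY$ is closed, it is the whole image. In particular, it contains $\sigma$.
\end{proof}

Proposition~\ref{vanishing} and Theorem~\ref{nonvanishing} together prove Theorem~\ref{main}.

\section{Complements}

The Verdier dual of $\CF_\sigma$ is an eigensheaf for the image $\sigma^*$ of $\sigma$ under the Chevalley involution. By Theorem~\ref{glc}(3), we have $\BD\CF_\sigma\simeq\CF_{\sigma^*}$.

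\subsection{Euler characteristics}
The reduction to opers in the following proof is modelled on the calculation by Gaitsgory--Raskin of the characteristic cycle of $\CF_\sigma$ \cite[Part I]{GLC}.

\begin{proof}[Proof of Theorem~\ref{index}]
By Lemma~\ref{transform}, $\chi(\RHom(\CM,\CF_\sigma))$ is the rank of $\widehat\CM$ at the generic point of $\LSi$. So it does not depend on $\sigma$.

Take $n=0$ in Section~\ref{scomm}. The module $\CB_u$ is then the Beilinson--Drinfeld eigensheaf of an oper, and it agrees with the eigensheaf of Theorem~\ref{glc} \cite{GLC}. So we may choose $\sigma$ with $\BD\CF_\sigma\simeq\CB_u$. By Lemma~\ref{rees}, $\RHom(\CM,\CF_\sigma)[N]$ is the fiber at $(u,1)$ of the perfect complex $\CR(\BD\CM)$ on $\CA\times\BA^1$. It has the same Euler characteristic as the fiber at $(a,0)$, for general $a$.

Over a neighborhood of $a$, Higgs bundles have no automorphisms, since $G$ is adjoint. There the sheaf $\gr\BD\CM$ is finite and flat over $\CA$, of rank $\deg\BD\CM=\deg\CM$. This proves the formula. The assertion about periods follows from Proposition~\ref{cc}.
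\end{proof}

\subsection{Compact supports}
Periods are often defined using compactly supported cohomology. The criterion is the same.

\begin{thm}
For an irreducible local system $\sigma$, the complex $R\Gamma_c(\Bun_H,\fp^*\CF_\sigma)$ is nonzero if and only if $\sigma$ reduces to $\chH$.
\end{thm}

\begin{proof}
The complex is dual to $\Per_H(\sigma^*)$. So it suffices to show that the Chevalley involution preserves the conjugacy class of $\chH$, when $\chH$ lies in no proper Levi subgroup. In that case $\check\fh$ is generated by subalgebras of types (a) and (b). By Step 3 of the proof of Proposition~\ref{structure}, the pairs $\{i,j\}$ of type (b) are disjoint. So $\Sigma$ determines these subalgebras up to simultaneous conjugation by $\chT$. A Chevalley involution which inverts $\chT$ takes them to subalgebras of the same form.
\end{proof}

\begin{thebibliography}{AGKRRV}

\bibitem[Ak]{Ak} D.~Akhiezer, \emph{Equivariant completions of homogeneous algebraic varieties by homogeneous divisors}, Ann. Global Anal. Geom. 1 (1983).

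\bibitem[AHH]{AHH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum, Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BS]{BS} D.~Baraglia, L.~Schaposnik, \emph{Real structures on moduli spaces of Higgs bundles}, Adv. Theor. Math. Phys. 20 (2016).

\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BK]{BK} Y.~Benoist, T.~Kobayashi, \emph{Tempered homogeneous spaces III}, J. Lie Theory 31 (2021).

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BG]{BG} A.~Braverman, D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).

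\bibitem[Br]{Br} M.~Brion, \emph{Vers une g\'en\'eralisation des espaces sym\'etriques}, J. Algebra 134 (1990).

\bibitem[CW]{CW} K.~Chen, Z.~Wang, \emph{Gross--Prasad conjecture in geometric Langlands}, arXiv:2610.36377.

\bibitem[CN]{CN} T.-H.~Chen, D.~Nadler, \emph{Real groups, symmetric varieties and Langlands duality}, arXiv:2403.13995.

\bibitem[DG1]{DG1} V.~Drinfeld, D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).

\bibitem[DG2]{DG2} V.~Drinfeld, D.~Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

\bibitem[DG3]{DG3} V.~Drinfeld, D.~Gaitsgory, \emph{Geometric constant term functor(s)}, Selecta Math. 22 (2016).

\bibitem[FR]{FR} J.~F{\ae}rgeman, S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

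\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[FF]{FF} B.~Feigin, E.~Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

\bibitem[FW]{FW} T.~Feng, J.~Wang, \emph{Geometric Langlands duality for periods}, Geom. Funct. Anal. 35 (2025).

\bibitem[FK]{FK} J.~Franecki, M.~Kapranov, \emph{The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000).

\bibitem[GN1]{GN1} D.~Gaitsgory, D.~Nadler, \emph{Hecke operators on quasimaps into horospherical varieties}, Doc. Math. 14 (2009).

\bibitem[GN2]{GN2} D.~Gaitsgory, D.~Nadler, \emph{Spherical varieties and Langlands duality}, Mosc. Math. J. 10 (2010).

\bibitem[GLC]{GLC} D.~Gaitsgory, S.~Raskin, et al., \emph{Proof of the geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

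\bibitem[Gi]{Gi} V.~Ginzburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).

\bibitem[GR]{GR} V.~Ginzburg, N.~Rozenblyum, \emph{Gaiotto's Lagrangian subvarieties via derived symplectic geometry}, Algebr. Represent. Theory 21 (2018).

\bibitem[HZ]{HZ} A.~Fernandez Herrero, S.~Zhang, \emph{Meromorphic Hodge moduli spaces for reductive groups in arbitrary characteristic}, arXiv:2307.16755.

\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Kn1]{Kn1} F.~Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. 99 (1990).

\bibitem[Kn2]{Kn2} F.~Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. 116 (1994).

\bibitem[KnS]{KnS} F.~Knop, B.~Schalke, \emph{The dual group of a spherical variety}, Trans. Moscow Math. Soc. 78 (2017).

\bibitem[KP]{KP} D.~Kubrak, A.~Prikhodko, \emph{Hodge-to-de Rham degeneration for stacks}, arXiv:1910.12665.

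\bibitem[La]{La} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LV]{LV} D.~Luna, Th.~Vust, \emph{Plongements d'espaces homog\`enes}, Comment. Math. Helv. 58 (1983).

\bibitem[Ly1]{Ly1} S.~Lysenko, \emph{Geometric Waldspurger periods}, Compos. Math. 144 (2008).

\bibitem[Ly2]{Ly2} S.~Lysenko, \emph{Linear periods of automorphic sheaves for $GL_{2n}$}, Int. Math. Res. Not. (2022).

\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[Ro]{Ro} P.~Roberts, \emph{Le th\'eor\`eme d'intersection}, C. R. Acad. Sci. Paris 304 (1987).

\bibitem[SV]{SV} Y.~Sakellaridis, A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Te]{Te} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

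\end{thebibliography}

\end{document}
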